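\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\dOm}{\partial\Omega}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp Weyl Asymptotics for Krein Laplacians]{Sharp Weyl Asymptotics for Perturbed\\ Krein Laplacians in Lipschitz Domains}
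\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P20, 35J25; Secondary 35J40, 47B25.}
\keywords{Lipschitz domains, Krein Laplacian, Dirichlet Laplacian, Weyl asymptotics, buckling problem, billiards}

\begin{abstract}
Let $\Om\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain and $0\le V\in L^\infty(\Om)$. We prove that the number of positive eigenvalues up to $\lambda$ of the Krein--von Neumann extension of $-\Delta+V$ is
\[
(2\pi)^{-n}v_n|\Om|\,\lambda^{n/2}+O\big(\lambda^{(n-1)/2}\big)\quad\text{as }\lambda\to\infty,
\]
where $v_n$ is the volume of the unit ball. The order of the remainder is optimal for every $\Om$ and $V$. The same formula holds for the Dirichlet realization, so the logarithm in Courant's estimate can be removed in all Lipschitz domains.

We also obtain the second term conjectured for the buckling problem by Buoso, Luzzini, Provenzano, and Stubbe. It is valid in every Lipschitz domain after averaging over spectral windows of length $\gg\lambda^{1/2}$. It is valid without averaging if the boundary is smooth near almost every point and the periodic billiard trajectories have measure zero.
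\end{abstract}

\maketitle

{\scriptsize \tableofcontents}

\section{Introduction}\label{s1}

By Weyl's law, the number of Dirichlet eigenvalues up to $\lambda$ of a bounded open set $\Om\subset\R^n$ is asymptotic to $c_n|\Om|\lambda^{n/2}$. Here $c_n:=(2\pi)^{-n}v_n$, and $v_n$ is the volume of the unit ball. What is known about the remainder depends on the boundary. Courant's method \cite{Co20} bounds it by
\begin{equation}\label{courant}
O\big(\lambda^{(n-1)/2}\log\lambda\big),
\end{equation}
and this holds in every Lipschitz domain (see \cite{NS05}, and \cite{JL25} for explicit constants). For smooth boundaries, Seeley \cite{Se80} removed the logarithm, and Ivrii \cite{Iv80} established the second term when the periodic billiard trajectories have measure zero; see also \cite{SV97}. Ivrii \cite{Iv03} later treated $C^1$ boundaries satisfying a Dini-type condition.

In Lipschitz domains, Frank and Larson \cite{FL25} proved two-term asymptotics for the Riesz means of every positive order. For the counting function itself we know of no bound better than \eqref{courant} in this generality. For planar Jordan domains, Baur \cite{Ba26}, building on work of Tang and Wang, has recently expressed the Dirichlet remainder exactly as a sum of eigenphases, by a method specific to two dimensions.

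Less is known for the Krein--von Neumann extension, which is our main subject. We work under the following assumptions.

\begin{hypothesis}\label{h1}
Let $n\ge2$, let $\emptyset\neq\Om\subset\R^n$ be a bounded Lipschitz domain, and let $0\le V\in L^\infty(\Om)$.
\end{hypothesis}

The Krein--von Neumann extension $H_{K,\Om}$ of $(-\Delta+V)|_{C_0^\infty(\Om)}$ acts as $-\Delta+V$ on
\begin{equation}\label{domK}
\dom(H_{K,\Om})=H_0^2(\Om)\dotplus\{h\in L^2(\Om)\,|\,(-\Delta+V)h=0\}.
\end{equation}
Its positive eigenvalues $\lambda_1\le\lambda_2\le\cdots$ are those of the buckling problem
\[
(-\Delta+V)^2u=\lambda(-\Delta+V)u,\quad u\in H_0^2(\Om).
\]
We write $N_{K,\Om}(\lambda):=\#\{j\,|\,\lambda_j\le\lambda\}$, and $N_{D,\Om}$ for the counting function of the Dirichlet realization of $-\Delta+V$.

Alonso and Simon \cite{AS80} asked whether $N_{K,\Om}$ obeys Weyl's law, and Grubb \cite{Gr83} proved this for smooth domains. Ashbaugh, Gesztesy, Mitrea, and Teschl \cite{AGMT10}, relying on a theorem of Kozlov, obtained the remainder $O\big(\lambda^{(n-(1/2))/2}\big)$ in quasi-convex domains. Behrndt, Gesztesy, Micheler, and Mitrea \cite{BGMM16} extended this to Lipschitz domains. For smooth data, Grubb \cite{Gr12} reached $O\big(\lambda^{(n-1+\eps)/2}\big)$ for every $\eps>0$. Buoso, Luzzini, Provenzano, and Stubbe \cite[Conjecture 1.2]{BLPS21} conjectured that, for smooth $\Om$ and $V=0$, the counting function equals
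\begin{equation}\label{W}
W(\lambda):=c_n|\Om|\lambda^{n/2}-b_n|\dOm|\lambda^{(n-1)/2}
\end{equation}
up to $o\big(\lambda^{(n-1)/2}\big)$, where $|\dOm|$ is the surface measure of the boundary and
\[
b_n:=(2\pi)^{1-n}v_{n-1}\bigg(\frac14+\frac{\Gamma(n/2)}{2\sqrt\pi\,\Gamma((n+1)/2)}\bigg).
\]
This is known for balls \cite{AGMT10}, \cite{BLPS21}. Related heat trace formulas for smooth planar domains appear in \cite{Li24}. Our result is the following.

\begin{theorem}\label{main}
Assume Hypothesis \ref{h1}.
\begin{enumerate}
\item[$(i)$] For $X\in\{K,D\}$,
\begin{equation}\label{m1}
N_{X,\Om}(\lambda)=c_n|\Om|\lambda^{n/2}+O\big(\lambda^{(n-1)/2}\big)\quad\text{as }\lambda\to\infty.
\end{equation}
\item[$(ii)$] If $\Om$ is convex and $V=0$, then, with $C_n$ depending only on $n$,
\[
\big|N_{X,\Om}(\lambda)-c_n|\Om|\lambda^{n/2}\big|\le C_n|\dOm|\lambda^{(n-1)/2},\quad\lambda>0,\ X\in\{K,D\}.
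\]
\item[$(iii)$] If $\Lambda=\Lambda(\lambda)\le\lambda$ and $\Lambda/\sqrt\lambda\to\infty$ as $\lambda\to\infty$, then
\begin{equation}\label{m3}
\frac1\Lambda\int_\lambda^{\lambda+\Lambda}\big(N_{K,\Om}(s)-W(s)\big)\,ds=o\big(\lambda^{(n-1)/2}\big).
\end{equation}
In particular, for $X=K$ the remainder in \eqref{m1} is never $o\big(\lambda^{(n-1)/2}\big)$. Moreover, for every $\gamma>0$,
\begin{equation}\label{m4}
\sum_j(\lambda-\lambda_j)_+^\gamma=\gamma\int_0^\lambda(\lambda-s)^{\gamma-1}W(s)\,ds+o\big(\lambda^{\gamma+(n-1)/2}\big).
\end{equation}
\item[$(iv)$] If $\dOm$ is $C^\infty$ near almost every one of its points and the periodic points of the billiard flow have measure zero, then
\begin{equation}\label{m5}
N_{K,\Om}(\lambda)=W(\lambda)+o\big(\lambda^{(n-1)/2}\big)\quad\text{as }\lambda\to\infty.
\end{equation}
\end{enumerate}
\end{theorem}

Parts $(i)$ and $(iii)$ determine the order of the remainder completely. Part $(iv)$ falls short of the full conjecture, because of its dynamical hypothesis, which is the same as in Ivrii's theorem. That hypothesis holds for polyhedra, and according to the recent preprint \cite{IC26} it holds for all smooth planar domains. Granting \cite{IC26}, the conjecture therefore follows for $n=2$. For general smooth domains with $n\ge3$ we do not remove the hypothesis.

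The proof of $(i)$ starts from an idea familiar from the work of Seeley and Ivrii: a wave packet needs to be followed in only one direction of time. Let $\ell(x,\theta)$ be the length of the chord of $\Om$ through $x$ with direction $\theta$. Forward or backward, a packet at $(x,\theta)$ travels freely for half this length, so it contributes $O\big(\lambda^{(n-1)/2}/\ell(x,\theta)\big)$ to the remainder. Bounding $\ell$ below by the distance to the boundary produces the logarithm in \eqref{courant}. However, $1/\ell$ is integrable, because its integral along each chord is one; this is a case of Santal\'o's formula. We show that the integrability persists when chords are thickened to tubes. No reflection has to be analyzed, which is why neither the roughness of the boundary nor the nonlocal boundary condition is an obstacle.

For $(iii)$ we blow up at almost every boundary point, in the spirit of Brown's treatment of the heat trace \cite{Br93}. For $(iv)$ we adapt the standard reflection of wave packets (cf.\ \cite{Ra82}) to the domain \eqref{domK}.

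Throughout, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$, the inner product is linear in the second argument, and $d(x):=\dist(x,\R^n\setminus\Om)$. Sets such as $\{d<t\}$ are understood as subsets of $\Om$.

\section{The Krein--von Neumann Extension and the Buckling Problem}\label{s2}

This section recalls the abstract facts we need and reduces the problem to constant potentials.

Assume Hypothesis \ref{h1}, and let $S$ be $-\Delta+V$ on $H_0^2(\Om)$, a closed and strictly positive operator. By \cite[Section 2]{AGMT10}, the kernel of $H_{K,\Om}$ is $\ker(S^*)$, its orthogonal complement $\ran(S)$ has an orthonormal basis of eigenfunctions $w_j$ with eigenvalues $\lambda_j$, and $N_{K,\Om}\le N_{D,\Om}$. Write $w_j=u_j+h_j$ according to \eqref{domK}. Since $h_i\perp w_j$,
\begin{equation}\label{uj}
Su_j=\lambda_jw_j,\quad (u_i,Su_j)=\lambda_j\delta_{i,j}.
\end{equation}
Every $u\in H_0^2(\Om)$ has an expansion $u=\sum_ja_ju_j$, and
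\[
\|(S-\lambda/2)u\|^2-(\lambda/2)^2\|u\|^2=\|Su\|^2-\lambda(u,Su)=\sum_j|a_j|^2\lambda_j(\lambda_j-\lambda).
\]
Hence, for $\lambda>0$, $N_{K,\Om}(\lambda)$ is the largest dimension of a subspace of $H_0^2(\Om)$ on which
\begin{equation}\label{glaz}
\|(S-\lambda/2)u\|\le(\lambda/2)\|u\|.
\end{equation}

Let $A_D$ be the Dirichlet Laplacian. For $m\ge0$, let $A_m$ act as $-\Delta$ on
\[
\dom(A_m):=H_0^2(\Om)\dotplus\cK_m,\quad\cK_m:=\{h\in L^2(\Om)\,|\,\Delta h=m^2h\}.
\]
Thus $A_m+m^2$ is the Krein--von Neumann extension for the potential $m^2$. We write $N(\lambda;A)$ for the number of eigenvalues of $A$ in $(0,\lambda]$. Apart from the eigenspace $\cK_m$, the eigenvalues of $A_m$ dominate those of $A_D$. So they are positive, and
\begin{equation}\label{KD}
N(\lambda;A_m)\le N(\lambda;A_D).
\end{equation}

\begin{lemma}\label{lV}
Assume Hypothesis \ref{h1}, and put $m^2:=\|V\|_\infty$. For $\lambda>m^2$,
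\begin{gather*}
N(\lambda-m^2;A_0)\le N_{K,\Om}(\lambda)\le N(\lambda;A_m),\\
N(\lambda-m^2;A_D)\le N_{D,\Om}(\lambda)\le N(\lambda;A_D).
\end{gather*}
\end{lemma}

\begin{proof}
The second line follows from the min-max principle. For the first, put $q(u):=\|(-\Delta-(\lambda-m^2)/2)u\|$. By \eqref{glaz}, the numbers $N(\lambda-m^2;A_0)$ and $N(\lambda;A_m)$ correspond to the conditions $q(u)\le\frac12(\lambda-m^2)\|u\|$ and $q(u)\le\frac12(\lambda+m^2)\|u\|$, respectively. Since $|V-m^2/2|\le m^2/2$, the quantities $q(u)$ and $\|(S-\lambda/2)u\|$ differ by at most $\frac12m^2\|u\|$.
\end{proof}

Shifting $\lambda$ by $m^2$ changes each term of $W(\lambda)$ by $O(\lambda^{n/2-1})$. It therefore suffices to prove Theorem \ref{main} for the functions $N(\cdot\,;A_m)$, $m\ge0$, and $N(\cdot\,;A_D)$.

\section{Local Spectral Estimates for Self-Adjoint Extensions}\label{s3}

The estimates in this section do not depend on the boundary condition.

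\begin{hypothesis}\label{h3}
Let $\Om\subset\R^n$ be open, $n\ge2$, let $A$ be any self-adjoint extension of $-\Delta|_{C_0^\infty(\Om)}$ in $L^2(\Om)$, and let $\chi\in C_0^\infty(\Om)$ be real-valued.
\end{hypothesis}

Let $E(\lambda)$ be the spectral projection of $A$ for $(-\infty,\lambda]$, and define the local remainder
\[
\cR_\chi(\lambda):=\tr(\chi E(\lambda)\chi)-c_n\lambda_+^{n/2}\|\chi\|^2.
\]
Below, $C_\chi$ denotes constants depending only on $n$ and on a bound for $\|\chi\|_{H^{2n+4}}$. Put $\phi_\xi(x):=\chi(x)e^{i\xi\cdot x}$, and let $\mu_\xi$ be the spectral measure of $A$ in the vector $\phi_\xi$. Plancherel's theorem, applied to an orthonormal basis of $\ran(E(k^2))$, gives
\begin{equation}\label{planch}
\cR_\chi(k^2)=(2\pi)^{-n}\int_{\R^n}\Big(\mu_\xi\big((-\infty,k^2]\big)-\|\chi\|^2\one_{\{|\xi|\le k\}}\Big)d\xi.
\end{equation}
Since $(A-|\xi|^2)^p\phi_\xi=e^{i\xi\cdot x}(-\Delta-2i\xi\cdot\nabla)^p\chi$, we have for $1\le p\le n+2$
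\begin{equation}\label{mom}
\int(s-|\xi|^2)\,d\mu_\xi(s)=\|\nabla\chi\|^2,\quad\int(s-|\xi|^2)^{2p}\,d\mu_\xi(s)\le C_\chi(1+|\xi|)^{2p}.
\end{equation}
Let $Z_\xi:=\{s\,|\,|s-|\xi|^2|\ge|k^2-|\xi|^2|\}$. For $k\ge1$, Chebyshev's inequality yields
\begin{equation}\label{cheb}
\mu_\xi(Z_\xi)\le C_\chi\big(1+\big||\xi|-k\big|\big)^{-2n-4}.
\end{equation}

\begin{lemma}\label{lriesz}
Assume Hypothesis \ref{h3}. Then $\int_{-\infty}^\lambda\cR_\chi(s)\,ds=O(\lambda^{n/2})$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
With $\lambda=k^2$, the integral equals
\[
(2\pi)^{-n}\iint\big[(k^2-s)_+-(k^2-|\xi|^2)_+\big]\,d\mu_\xi(s)\,d\xi.
\]
The bracket differs from $-(s-|\xi|^2)\one_{\{|\xi|\le k\}}$ by at most $|s-|\xi|^2|\one_{Z_\xi}(s)$. By \eqref{mom}, \eqref{cheb}, and the Cauchy--Schwarz inequality, the inner integral is at most
\[
C_\chi\one_{\{|\xi|\le k\}}+C_\chi(1+|\xi|)\big(1+\big||\xi|-k\big|\big)^{-n-2}
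\]
in absolute value. The $\xi$-integral of this expression is $O(k^n)$.
\end{proof}

Next we compare the evolution of $\phi_\xi$ with rigid translation. For $\theta\in S^{n-1}$, $\rho,s\in\R$, and $r:=k+\rho$, set
\begin{equation}\label{D}
D_k(\theta,\rho,s):=\big(\phi_{r\theta},e^{-is(A-r^2)/(2k)}\phi_{r\theta}\big)-\big(\chi,\chi(\cdot-s\theta)\big).
\end{equation}
The last term is real and even in $s$, so
\begin{equation}\label{sym}
D_k(\theta,\rho,-s)=\overline{D_k(\theta,\rho,s)}.
\end{equation}

\begin{lemma}\label{ltaub}
Assume Hypothesis \ref{h3}. Let $1\le R\le k/2$, and let $T\colon S^{n-1}\to(0,\infty)$ be measurable. Then
\[
\frac{|\cR_\chi(k^2)|}{k^{n-1}}\le\frac{C_\chi}{R}+C_n\int_{S^{n-1}}\bigg(\frac{\|\chi\|^2}{T(\theta)}+\int_{-R}^R\int_0^{T(\theta)}|D_k(\theta,\rho,s)|\,\frac{ds}{s}\,d\rho\bigg)d\theta.
\]
\end{lemma}

\begin{proof}
By \eqref{cheb}, the region $\big||\xi|-k\big|>R$ contributes at most $C_\chi k^{n-1}/R$ to \eqref{planch}. Fix $\theta$, let $\widehat\chi$ be the unitary Fourier transform of $\chi$, and put
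\begin{align*}
F(\lambda)&:=\int_{k-R}^{k+R}\mu_{r\theta}\big((-\infty,\lambda]\big)\,r^{n-1}dr,\\
G(\lambda)&:=\int_{\R^n}\int_{k-R}^{k+R}\one_{\{r^2+2k\theta\cdot\omega\le\lambda\}}\,r^{n-1}dr\,|\widehat\chi(\omega)|^2d\omega.
\end{align*}
These are distribution functions of finite positive measures with equal mass, and $G'\le(2k)^{n-2}\|\chi\|^2$. Esseen's smoothing inequality \cite[Chapter V, Section 1]{Pe75} states that, for every $\tau>0$ and with an absolute constant $C$,
\[
\sup|F-G|\le C\int_{-\tau}^{\tau}\bigg|\int e^{-it\lambda}\,d(F-G)(\lambda)\bigg|\frac{dt}{|t|}+\frac C\tau\sup G'.
\]
The Fourier transform occurring here is $\int_{-R}^Re^{-itr^2}D_k(\theta,\rho,2kt)\,r^{n-1}d\rho$. Taking $\tau=T(\theta)/(2k)$ and using \eqref{sym}, we bound $|F(k^2)-G(k^2)|$ by $C_nk^{n-1}$ times the integrand in the statement.

It remains to evaluate $G(k^2)$. Let $J(\omega)$ be the inner integral in $G(k^2)$, so that $J(0)=\int_{k-R}^kr^{n-1}dr$. Then
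\[
\big|J(\omega)-J(0)+k^{n-1}\theta\cdot\omega\big|\le C_nk^{n-1}|\omega|^2/R.
\]
For $|\omega|\le R/4$ this follows from $J(\omega)-J(0)=((k^2-2k\theta\cdot\omega)^{n/2}-k^n)/n$. For $|\omega|>R/4$ it follows from $0\le J\le C_nk^{n-1}R$. Since $|\widehat\chi|^2$ is even, $G(k^2)$ differs from $\|\chi\|^2J(0)$ by at most $C_\chi k^{n-1}/R$. Integration over $\theta$ completes the proof.
\end{proof}

We call $T>0$ a \emph{free length} for $(\chi,\theta)$ if $\supp(\chi)+s\theta\subset\Om$ either for all $s\in[0,T]$ or for all $s\in[-T,0]$.

\begin{lemma}\label{lfree}
Assume Hypothesis \ref{h3}. If $T$ is a free length for $(\chi,\theta)$, then
\[
|D_k(\theta,\rho,s)|\le C_\chi(1+|\rho|)|s|/k,\quad|s|\le T.
\]
\end{lemma}

\begin{proof}
On one of the two intervals, $v(s):=e^{ir\theta\cdot x}\chi(x-s\theta)$ belongs to $C_0^\infty(\Om)$, and
\[
\Big(i\partial_s-\frac{A-r^2}{2k}\Big)v(s)=\frac{e^{ir\theta\cdot x}}{2k}\big(2i\rho\,\theta\cdot\nabla\chi+\Delta\chi\big)(x-s\theta).
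\]
Duhamel's formula gives the estimate on that interval, and \eqref{sym} gives it on the other.
\end{proof}

\begin{proposition}\label{plocal}
Assume Hypothesis \ref{h3}. Suppose that $\chi$ is supported in a ball of radius $\sigma$, that $|\partial^\alpha\chi|\le M\sigma^{-|\alpha|}$ for $|\alpha|\le2n+4$, and that $T(\theta)$ is a free length depending measurably on $\theta$. If $k\sigma\ge4$, then
\[
|\cR_\chi(k^2)|\le C(n,M)\,k^{n-1}\sigma^n\bigg(\int_{S^{n-1}}\frac{d\theta}{T(\theta)}+\frac{1}{\sigma(k\sigma)^{1/4}}\bigg).
\]
\end{proposition}

\begin{proof}
By dilation we may assume $\sigma=1$. Apply Lemma \ref{ltaub} with $R=k^{1/4}$ and with $\min\{T(\theta),k^{1/4}\}$ in place of $T(\theta)$. By Lemma \ref{lfree}, the double integral is at most $C_\chi R^2k^{1/4}/k=C_\chi k^{-1/4}$.
\end{proof}

\section{Weyl Asymptotics with Sharp Remainder in Lipschitz Domains}\label{s4}

We first prove the geometric estimate that eliminates the logarithm. We then sum Proposition \ref{plocal} over a Whitney partition of unity.

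\subsection{An Estimate for Chord Lengths}

For $0\le\kappa<1$, $x\in\Om$, and $\theta\in S^{n-1}$, let $\ell_\kappa(x,\theta)$ be the length of the connected component containing $0$ of
\[
\{s\in\R\,|\,d(x+s\theta)>\kappa d(x)\}.
\]
This is a lower semicontinuous function of $(x,\theta)$.

\begin{lemma}\label{lchord}
Assume Hypothesis \ref{h1}. There exists $\kappa\in(0,1/2]$ such that
\[
I(x):=\int_{S^{n-1}}\frac{d\theta}{\ell_\kappa(x,\theta)}
\]
is integrable over $\Om$. If $\Om$ is convex, one can take $\kappa=1/2$, and $\int_\Om I\,dx\le C_n|\dOm|$.
\end{lemma}

\begin{proof}
Since $\ell_\kappa\ge(1-\kappa)d$, and $\ell_\kappa$ increases as $\kappa$ decreases, it suffices to work near one point $y\in\dOm$. In suitable coordinates, $\Om$ agrees in a ball $B(y,4r)$ with $G:=\{x_n>\varphi(x')\}$, where $\varphi$ is Lipschitz. Put $\delta(x):=x_n-\varphi(x')$ and $M:=(1+\|\nabla\varphi\|_\infty^2)^{1/2}$. Then $\delta/M\le d\le\delta$ on $G\cap B(y,2r)$.

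For $x\in\Om\cap B(y,r)$, let $x^*:=x-\frac12\delta(x)e_n\in G$. If $|s|<r$ and $x^*+s\theta\in G$, then
\[
\delta(x+s\theta)=\delta(x^*+s\theta)+\tfrac12\delta(x)>\tfrac12\delta(x),
\]
and hence $d(x+s\theta)>d(x)/(2M)$. With $\kappa=1/(2M)$ it follows that
\[
\ell_\kappa(x,\theta)\ge\min\{r,\ell_G(x^*,\theta)\},
\]
where $\ell_G(z,\theta)$ is the length of the chord of $G$ through $z$ with direction $\theta$. The map $x\mapsto x^*$ is injective, has Jacobian $1/2$, and takes values in a fixed ball $B$. Therefore
\[
\int_{\Om\cap B(y,r)}\frac{dx}{\ell_\kappa(x,\theta)}\le\frac{2|B|}{r}+2\int_{G\cap B}\frac{\one_{\{\ell_G(z,\theta)<r\}}}{\ell_G(z,\theta)}\,dz.
\]
Compute the last integral along the lines parallel to $\theta$. Each chord contributes at most $1$. Each contributing chord starts at a point of $\partial G\cap B'$, where $B'$ is the $r$-neighborhood of $B$, and different chords start at different points. By the area formula for the orthogonal projection of $\partial G$ onto $\theta^\perp$, the integral is at most the surface measure of $\partial G\cap B'$. This bound is independent of $\theta$.

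If $\Om$ is convex, then $d$ is concave on $\overline\Om$, so $\ell_{1/2}\ge\ell_0/2$. The integral $\int_\Om\ell_0(x,\theta)^{-1}dx$ is the measure of the projection of $\Om$ onto $\theta^\perp$, which is at most $|\dOm|$.
\end{proof}

\subsection{Summation over a Whitney Partition}

Fix $\kappa$ as in Lemma \ref{lchord}. We choose balls $B_l=B(y_l,\sigma_l)$ with $\sigma_l=\kappa d(y_l)/4$ and bounded overlap, and real functions $\chi_l\in C_0^\infty(B_l)$ forming a locally finite family with
\[
\sum_l\chi_l^2=1\ \text{ in }\Om,\quad|\partial^\alpha\chi_l|\le C_\alpha\sigma_l^{-|\alpha|}.
\]
Such a Whitney partition exists with constants depending only on $n$ and $\kappa$ (see \cite[Section 1.4]{Ho90}). For $t>0$ put
\[
\eta_t:=\sum_{\sigma_l<t}\chi_l^2.
\]
Then $0\le\eta_t\le1$, $\eta_t=1$ on $\{d<t\}$, $\eta_t=0$ on $\{d>Ct\}$, and $|\partial^\alpha\eta_t|\le C_\alpha d^{-|\alpha|}$. We also use the standard bounds
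\begin{equation}\label{layer}
|\{d<t\}|\le Ct,\quad\int_{\{d>t\}}d^{-a}\,dx\le C_at^{1-a},\quad t>0,\ a>1.
\end{equation}
The second follows from the first. For convex $\Om$, the first holds with $C=|\dOm|$.

For $A=A_m$ or $A=A_D$, let $e(\lambda;x)$ be the sum of $|w(x)|^2$ over an orthonormal basis of eigenfunctions $w$ with eigenvalues in $(0,\lambda]$. Thus $N(\lambda;A)=\int_\Om e(\lambda;x)\,dx$.

\begin{proposition}\label{psum}
Assume Hypothesis \ref{h1}, and let $A=A_m$ or $A=A_D$. For $k>0$, $L\ge4$, and $L/k\le\eps\le\infty$,
\begin{equation}\label{sum}
N(k^2;A)-c_n|\Om|k^n=\int_\Om\eta_{L/k}\big(e(k^2;x)-c_nk^n\big)dx+\sum_{\sigma_l\ge\eps}\cR_{\chi_l}(k^2)+\mathcal E,
\end{equation}
where, with $C$ depending only on $\Om$,
\[
|\mathcal E|\le Ck^{n-1}\bigg(L^{-1/4}+\int_{\{d<C\eps\}}I\,dx\bigg).
\]
\end{proposition}

\begin{proof}
Let $P$ be the orthogonal projection onto $\cK_m$ if $A=A_m$, and $P=0$ if $A=A_D$. Since $\int\chi_l^2e(k^2;x)\,dx=\tr(\chi_l(E(k^2)-P)\chi_l)$,
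\[
\mathcal E=\sum_{L/k\le\sigma_l<\eps}\cR_{\chi_l}(k^2)-\sum_{\sigma_l\ge L/k}\tr(\chi_lP\chi_l).
\]
For $h\in\cK_m$ the function $|h|^2$ is subharmonic, so $|h(x)|^2\le\|h\|^2/(v_nd(x)^n)$. The diagonal of the kernel of $P$ is therefore at most $1/(v_nd^n)$. By \eqref{layer}, the second sum is at most $C(k/L)^{n-1}$.

If $x\in B_l$, then $\kappa d(x)\ge3\sigma_l$. So $d(x+s\theta)\ge\kappa d(x)$ implies $B_l+s\theta\subset\Om$, and $\ell_\kappa(x,\theta)/2$ is a free length for $(\chi_l,\theta)$. Apply Proposition \ref{plocal} and average over $x\in B_l$. For $k\sigma_l\ge4$ this gives
\[
|\cR_{\chi_l}(k^2)|\le Ck^{n-1}\int_{B_l}\big(I+k^{-1/4}d^{-5/4}\big)dx.
\]
Now sum over $l$, using the bounded overlap and \eqref{layer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,$(i)$, $(ii)$]
Take $L=4$ and $\eps=\infty$ in \eqref{sum}. By Lemma \ref{lchord} and \eqref{layer},
\begin{equation}\label{sum4}
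N(k^2;A)=c_n|\Om|k^n+\int_\Om\eta_{4/k}\,e(k^2;x)\,dx+O(k^{n-1})
\end{equation}
uniformly for $k>0$. The integral is nonnegative, which proves the lower bound for $A_m$ and $A_D$. The Dirichlet heat kernel at time $k^{-2}$ is dominated by the free one, so $e(k^2;x)\le C_nk^n$ for $A_D$. In that case the integral is $O(k^{n-1})$, which proves the upper bound for $A_D$. By \eqref{KD} the upper bound holds for $A_m$ as well. Lemma \ref{lV} now gives $(i)$.

If $\Om$ is convex, then $\kappa=1/2$, and $\Om$ enters the constants only through $\int I\,dx$ and \eqref{layer}. Each of these contributes a factor $C_n|\dOm|$. This proves $(ii)$.
\end{proof}

Inserting the upper bound back into \eqref{sum4}, we obtain for $A=A_m$
\begin{equation}\label{bl}
\int_\Om\eta_{4/k}\,e(k^2;x)\,dx\le Ck^{n-1},\quad k>0.
\end{equation}

\begin{remark}
The same proof gives \eqref{m1} for the Neumann Laplacian on a bounded Lipschitz domain. One takes $P$ to be the projection onto its kernel and uses the bound $e(k^2;x)\le Ck^n$, $k\ge1$, from \cite[Section 2.1]{FL25}.
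\end{remark}

\section{The Boundary Term for the Krein Laplacian}\label{s5}

In this section we assume Hypothesis \ref{h1}, fix $m\ge0$, and take $A=A_m$. We evaluate the first term on the right of \eqref{sum} by comparison with a half-space.

\subsection{The Half-Space Model}

Write the points of $\R^n_+$ as $(x',t)$, $t>0$. Let $A_+$ be the self-adjoint operator in $L^2(\R^n_+)$ which, after Fourier transformation in $x'$, is the direct integral of the operators
\[
|\xi'|^2-\partial_t^2,\quad v'(0)+|\xi'|v(0)=0.
\]
Each fiber has the eigenvalue $0$, with eigenfunction $e^{-|\xi'|t}$. The rest of the fiber is diagonalized by $\sqrt{2/\pi}\cos(\tau t+\alpha)$, $\tau>0$, with energy $|\xi|^2$. Here $\xi=(\xi',\tau)$ and $e^{i\alpha}=(\tau+i|\xi'|)/|\xi|$. Consequently $A_+$ has no positive eigenvalues. The diagonal of the kernel of $\one_{(0,1]}(A_+)$ is $e_+(t)=c_n+g(t)$, where
\[
g(t)=(2\pi)^{-n}\int_{-1}^1e^{2i\tau t}q(\tau)\,d\tau,\quad q(\tau):=\int_{|\xi'|^2\le1-\tau^2}\frac{\tau+i|\xi'|}{\tau-i|\xi'|}\,d\xi'.
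\]
By scaling, the diagonal for $\one_{(0,\delta^2]}(A_+)$ is $\delta^ne_+(\delta t)$.

\begin{lemma}\label{lg}
The function $g$ is bounded, continuous, and integrable on $(0,\infty)$, and $\int_0^\infty g\,dt=-b_n$.
\end{lemma}

\begin{proof}
The function $q$ is continuous, $q(\pm1)=0$, and
\[
|q'(\tau)|\le C\big(1+\big|\log|\tau|\big|+(1-\tau^2)^{-1/2}\big).
\]
Its extension by zero thus lies in $W^{1,3/2}(\R)$. By the Hausdorff--Young inequality $tg(t)\in L^3$, and so $g\in L^1$. Abel summation gives
\[
\int_0^\infty g\,dt=\frac{(2\pi)^{-n}}2\bigg(\pi q(0)+i\,\mathrm{p.v.}\!\int_{-1}^1\frac{q(\tau)}\tau\,d\tau\bigg).
\]
Here $q(0)=-v_{n-1}$ and $\operatorname{Re}q$ is even, while
\[
\int_{-1}^1\frac{\operatorname{Im}q(\tau)}{\tau}\,d\tau=\int_{|\xi|\le1}\frac{2|\xi'|}{|\xi|^2}\,d\xi=2v_{n-1}\int_0^\pi\sin^{n-1}\beta\,d\beta=\frac{2v_{n-1}\sqrt\pi\,\Gamma(n/2)}{\Gamma((n+1)/2)}.
\]
Substitution yields $-b_n$.
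\end{proof}

\subsection{The Spectral Function in the Boundary Layer}

\begin{lemma}\label{lblow}
One has $e(k^2;x)\le C_n\max\{k^n,d(x)^{-n}\}$. Suppose that $\dOm$ has a tangent plane at $y$, with inner unit normal $\nu$, and that $t:=z\cdot\nu>0$. Then, for $0<\delta<1$,
\[
\lim_{k\to\infty}k^{-n}\big[e(k^2;y+z/k)-e(\delta^2k^2;y+z/k)\big]=e_+(t)-\delta^ne_+(\delta t).
\]
\end{lemma}

\begin{proof}
Take $\nu=e_n$ and $\Om_k:=k(\Om-y)$. Dilation turns $k^{-2}A$ into the operator $A^{k}$ on $\Om_k$ defined like $A_m$, with $m/k$ in place of $m$. Each compact subset of the open upper half-space is eventually contained in $\Om_k$, and each compact subset of the open lower half-space is eventually disjoint from $\Om_k$. We extend all functions by zero to $\R^n$.

Let $\Psi_\mu$ be the standard fundamental solution of $-\Delta+\mu^2$. Let $\cD$ be the span of $C_0^\infty(\R^n_+)$ and of the functions $h_a:=\partial_n^2\Psi_0(\cdot-a)|_{\R^n_+}$ with $a_n<0$. The partial Fourier transform of $h_a$ is a constant multiple of $|\xi'|e^{-ia'\cdot\xi'}e^{-|\xi'|(x_n-a_n)}$, so $h_a\in\ker(A_+)$.

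For nonreal $\zeta$, the space $(A_+-\zeta)\cD$ is dense in $L^2(\R^n_+)$. Indeed, a function orthogonal to it solves $-\Delta f=\overline\zeta f$. Its partial Fourier transform is therefore $c(\xi')e^{-\beta x_n}$, with $\beta^2=|\xi'|^2-\overline\zeta$ and $\operatorname{Re}\beta>0$. Orthogonality to $h_a$ for all $a'$ forces $c(\xi')/(\beta+|\xi'|)=0$ almost everywhere.

Every $v\in\cD$ is the $L^2(\R^n)$-limit of functions $v_k\in\dom(A^k)$ with $A^kv_k\to A_+v$. For a test function take $v_k=v$. For $h_a$ take $v_k=\partial_n^2\Psi_{m/k}(\cdot-a)|_{\Om_k}$, which satisfies $A^kv_k=-(m/k)^2v_k$. It converges by dominated convergence, since $|\nabla^2\Psi_\mu(x)|\le C|x|^{-n}$ uniformly in $\mu$. It follows that
\[
(A^k-\zeta)^{-1}(f|_{\Om_k})\to(A_+-\zeta)^{-1}f,\quad f\in L^2(\R^n_+).
\]
Hence the spectral measures of $A^k$ in any fixed $\psi\in C_0^\infty(\R^n_+)$ converge weakly to that of $A_+$.

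Choose $\psi\ge0$ with integral $1$, radial about $z$, and supported in the ball of radius $\frac12\min\{1,t\}$ about $z$. Solutions of $-\Delta w=sw$ satisfy the mean value formula $(\psi,w)=p(s)w(z)$, where
\[
p(s):=\int\psi(z+x)\cos(\sqrt s\,x_1)\,dx\ge\cos(1/2),\quad0\le s\le1.
\]
So the quantity whose limit we seek equals $\big(\psi,(p^{-2}\one_{(\delta^2,1]})(A^k)\psi\big)$. The limit measure has no atoms in $(0,\infty)$, so this converges to the same expression for $A_+$. By the mean value formula again, that expression is $e_+(t)-\delta^ne_+(\delta t)$.

Finally, the same representation at an arbitrary point $x\in\Om$, with $\delta=0$ and radius $\frac12\min\{1,kd(x)\}$, gives $e(k^2;x)\le Ck^n\|\psi\|^2$. This proves the first assertion.
\end{proof}

The bound in Lemma \ref{lblow} is not integrable up to the boundary, so the innermost part of the layer requires a separate argument. We use the Hardy inequalities for bounded Lipschitz domains \cite[Section 1.4.4]{Gri85},
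\begin{equation}\label{hardy}
\|u/d\|\le C\|\nabla u\|,\quad\|v/d^2\|+\|\nabla v/d\|\le C\|\Delta v\|,
\end{equation}
valid for $u\in H_0^1(\Om)$ and $v\in H_0^2(\Om)$.

\begin{lemma}\label{lthin}
One has $\displaystyle\lim_{\eps\downarrow0}\limsup_{k\to\infty}k^{1-n}\int_{\{kd<\eps\}}e(k^2;x)\,dx=0$.
\end{lemma}

\begin{proof}
We use the notation of \eqref{uj} for $S=-\Delta+m^2$. Let $k\ge m$ and $0<\delta<1$, and let $J$ be the set of $j$ with $\delta^2k^2<\lambda_j-m^2\le k^2$. Put $\zeta:=\eta_{1/k}$ and $f_j:=\zeta u_j\in H_0^2(\Om)$. We claim that
\begin{equation}\label{claim}
\sum_{j\in J}\|\zeta w_j\|^2\le Ck^{n-1},\quad\sum_{j\in J}\|\Delta f_j\|^2\le Ck^{n+3}.
\end{equation}
The first bound is contained in \eqref{bl}. Since
\[
\|\Delta f_j\|\le\|Sf_j\|\le2k^2\|\zeta w_j\|+\|[\Delta,\zeta]u_j\|,
\]
the second follows from \eqref{layer} once we show that
\begin{equation}\label{ptw}
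\sum_{j\in J}\big(|u_j(x)|^2+k^{-2}|\nabla u_j(x)|^2\big)\le Ck^n\quad\text{for }1\le kd(x)\le C.
\end{equation}
Let $u=\sum_{j\in J}a_ju_j$ with $\sum|a_j|^2=1$. By \eqref{uj}, $\|\nabla u\|^2\le2k^2$ and $\|(-\Delta+m^2)^pu\|\le(2k^2)^p$ for $p\ge1$. By \eqref{hardy}, the $L^2$-norm of $u$ on $B(x,1/(2k))$ is bounded by a constant. Interior elliptic estimates on this ball give $|u(x)|+k^{-1}|\nabla u(x)|\le Ck^{n/2}$. Taking the supremum over $(a_j)$ proves \eqref{ptw}, and hence \eqref{claim}.

For a large integer $M$, consider the logarithmic cutoff
\[
\vartheta:=\frac1M\sum_{p=M+1}^{2M}\eta_{2^{-p}/k}.
\]
It equals $1$ on $\{kd<4^{-M}\}$ and vanishes on $\{kd>C2^{-M}\}$. Moreover, $|\partial^\alpha\vartheta|\le CM^{-1}d^{-|\alpha|}$ for $|\alpha|=1,2$, and $\zeta=1$ on its support. Since $\vartheta u_j\in H_0^2(\Om)$, we have $(w_j,S(\vartheta u_j))=\lambda_j(w_j,\vartheta u_j)$. Together with $Su_j=\lambda_jw_j$ and \eqref{hardy}, this gives for $j\in J$
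\[
\int_\Om\vartheta|w_j|^2dx=(\zeta w_j,\vartheta f_j)+\lambda_j^{-1}(\zeta w_j,[\Delta,\vartheta]f_j)\le\frac{C}{M\delta^2k^2}\|\zeta w_j\|\,\|\Delta f_j\|.
\]
Sum over $J$ using \eqref{claim}, and estimate $e(\delta^2k^2;x)$ by \eqref{bl} with $\delta k$ in place of $k$. The result is
\[
\int_{\{kd<4^{-M}\}}e(k^2;x)\,dx\le C\big(M^{-1}\delta^{-2}+\delta^{n-1}\big)k^{n-1}.
\]
Let $M\to\infty$ and then $\delta\downarrow0$.
\end{proof}

\subsection{Identification of the Second Term}

The next result reduces the two-term law to finitely many interior remainders.

\begin{proposition}\label{pred}
Assume Hypothesis \ref{h1}. Then
\[
\lim_{\eps\downarrow0}\limsup_{\lambda\to\infty}\lambda^{-(n-1)/2}\bigg|N(\lambda;A_m)-W(\lambda)-\sum_{\sigma_l\ge\eps}\cR_{\chi_l}(\lambda)\bigg|=0.
\]
\end{proposition}

\begin{proof}
In a boundary chart write $x=(x',\varphi(x')+t/k)$, so that $k\,dx=dx'dt$. For almost every $x'$ we have $kd(x)\to t\nu_n(x')$ as $k\to\infty$, where $\nu_n=(1+|\nabla\varphi|^2)^{-1/2}$. Surface measure is $dx'/\nu_n$. A partition of unity and dominated convergence give, for continuous $f$ and $0\le a<b<\infty$,
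\begin{equation}\label{mink}
k\int_{\{a<kd<b\}}f(kd(x))\,dx\to|\dOm|\int_a^bf(t)\,dt.
\end{equation}
We claim that for every $b>0$,
\begin{equation}\label{L1}
k\int_{\{kd<b\}}\big|k^{-n}e(k^2;x)-e_+(kd(x))\big|\,dx\to0.
\end{equation}
The part $\{kd<a\}$ is small for small $a$, by Lemma \ref{lthin} and \eqref{layer}. If $\delta<\min\{1,4/b\}$, then the terms $k^{-n}e(\delta^2k^2;x)$ and $\delta^ne_+(\delta kd)$ contribute at most $C(\delta^{n-1}+b\delta^n)$, by \eqref{bl} and \eqref{layer}. For fixed $a$ and $\delta$, what remains tends to zero by Lemma \ref{lblow} and dominated convergence in the variables $(x',t)$. This proves \eqref{L1}.

Recall that $\eta_{L/k}=1$ on $\{kd<L\}$ and $\eta_{L/k}=0$ on $\{kd>CL\}$. By \eqref{mink}, \eqref{L1}, and Lemma \ref{lg},
\[
\limsup_{k\to\infty}\bigg|k^{1-n}\int_\Om\eta_{L/k}\big(e(k^2;x)-c_nk^n\big)dx+b_n|\dOm|\bigg|\le2|\dOm|\int_L^\infty|g|\,dt.
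\]
Insert this into \eqref{sum}, and let $L\to\infty$ and then $\eps\downarrow0$, using $I\in L^1(\Om)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,$(iii)$]
The sum in Proposition \ref{pred} is finite. By Lemma \ref{lriesz}, the mean of each $\cR_{\chi_l}$ over $[\lambda,\lambda+\Lambda]$ is $O(\lambda^{n/2}/\Lambda)=o(\lambda^{(n-1)/2})$. This proves \eqref{m3} for $A_m$, and Lemma \ref{lV} transfers it to $H_{K,\Om}$. The optimality of \eqref{m1} follows because $b_n>0$.

By \eqref{m1} and \eqref{m3}, the functions $u\mapsto\lambda^{-(n-1)/2}(N_{K,\Om}-W)(\lambda u)$ are uniformly bounded on $(0,1)$, and their integrals over each subinterval tend to zero. They therefore tend to zero weak-$*$ in $L^\infty(0,1)$. Pairing with $\gamma(1-u)^{\gamma-1}$ gives \eqref{m4}.
\end{proof}

\section{Two-Term Asymptotics and Periodic Billiard Trajectories}\label{s6}

In view of Proposition \ref{pred}, it remains to show that $\cR_\chi(k^2)=o(k^{n-1})$ for $A=A_m$ and each fixed $\chi$. This requires following waves through reflections. Let $\Phi_s$ denote the unit speed billiard flow.

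\begin{hypothesis}\label{h6}
In addition to Hypothesis \ref{h1}, assume that $\dOm$ is $C^\infty$ near almost every one of its points, and that the periodic points of $\Phi_s$ form a null set in $\Om\times S^{n-1}$.
\end{hypothesis}

Call $(x,\theta)\in\Om\times S^{n-1}$ \emph{regular} if its forward trajectory meets $\dOm$ only at smooth points, never tangentially or perpendicularly, and only finitely often in bounded time. Almost every point is regular. Indeed, the billiard map preserves the finite measure $|\theta\cdot\nu|\,d\theta\,d\mathcal H^{n-1}$, for which the excluded collisions form a null set. By Poincar\'e recurrence, almost every trajectory has infinite length. Near a regular point, the collisions up to any fixed time depend smoothly on the initial data.

Put $h:=1/k$ and $U(s):=e^{-isA/(2k)}$. A \emph{packet} at $(y,\theta)\in\R^n\times S^{n-1}$ is a family of functions
\[
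e^{i(\gamma+\theta\cdot(x-y))/h}F\big(h^{-1/2}(x-y);h\big),\quad F\sim\sum_{j\ge0}h^{j/2}F_j\ \text{ in }\cS(\R^n),
\]
with $\gamma\in\R$. Its evolution under $i\partial_sv=-(h/2)\Delta v$ in $\R^n$ is a packet at $(y+s\theta,\theta)$, with profile $e^{is\Delta/2}F$. Outside any fixed neighborhood of its center, a packet is $O(h^\infty)$ with all derivatives. Two packets at a fixed positive distance in phase space have inner product $O(h^\infty)$.

\begin{lemma}\label{lrefl}
Assume Hypothesis \ref{h6}. Let $(x_0,\theta_0)$ be regular, let $T>0$, and let $s_0>0$ be small. Let $v$ be a packet at a point $(y,\theta)$ close to $(x_0,\theta_0)$, and let $0\le s\le T$. Modulo $O(h^\infty)$ in $L^2(\Om)$, the function $U(s)(v|_\Om)$ is
\begin{enumerate}
\item[$(i)$] a packet at $\Phi_s(y,\theta)$, if $s$ is at least $s_0$ away from all collision times;
\item[$(ii)$] a sum of two packets centered within distance $s_0$ of $\dOm$, otherwise.
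\end{enumerate}
The estimates are uniform in $s$, in $(y,\theta)$, and in profiles with uniform expansions.
\end{lemma}

\begin{proof}
By Duhamel's formula it suffices to construct functions of this form which, after a correction of size $O(h^\infty)$, lie in $\dom(A)$ and solve $i\partial_sv=(h/2)Av$ up to $O(h^\infty)$. Between collisions we cut off the free packet near its center, which gives an element of $C_0^\infty(\Om)$.

Now let a collision occur at $x=0$, $s=0$. Choose coordinates in which $\Om=\{x_n>\varphi(x')\}$ near $0$, with $\varphi(0)=0$ and $\nabla\varphi(0)=0$. The incoming and outgoing directions are $\theta^-$ and $\theta^+$, where $\theta^\pm=(\theta',\pm\tau)$, $\tau>0$, and $\theta'\ne0$. Up to a common constant phase, the corresponding free packets are
\[
v^\pm=e^{i(\theta^\pm\cdot x-s/2)/h}\big(e^{is\Delta/2}F^\pm\big)\big(h^{-1/2}(x-s\theta^\pm)\big).
\]
The profile $F^-$ is given, and $F^+$ is to be found. For small $x$ and $s$, introduce
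\[
X:=h^{-1/2}x',\quad\Sigma:=h^{-1/2}s,\quad z:=(x_n-\varphi(x'))/h,\quad\mathbf e:=e^{i(\theta'\cdot x'-s/2)/h}.
\]
On the boundary $z=0$, Taylor expansion gives $v^\pm\sim\mathbf e\sum_jh^{j/2}G_j^\pm(X,\Sigma)$, with
\[
G_j^\pm=e^{\pm i\tau\varphi_2(X)}F_j^\pm(X-\Sigma\theta',\mp\tau\Sigma)+\cdots.
\]
Here $\varphi_2$ is the quadratic Taylor polynomial of $\varphi$, and dots stand for Schwartz functions determined by coefficients of index less than $j$. Because $\tau\ne0$, the remainders decay rapidly in $(X,\Sigma)$, and the displayed map from $F_j^\pm$ to $G_j^\pm$ is a bijection of $\cS(\R^n)$. We may therefore prescribe $G_j^+$ instead of $F_j^+$. The corresponding coefficient of $h\partial_nv^\pm$ is $\pm i\tau G_j^\pm+\cdots$.

We also need an evanescent wave $w\sim\mathbf e\sum_jh^{j/2}Y_j(X,\Sigma,z)$ with $(\Delta-m^2)w=O(h^\infty)$ for $z\ge0$. In the new variables,
\[
\mathbf e^{-1}h^2(\Delta-m^2)\,\mathbf e\sim\partial_z^2-|\theta'|^2+\sum_{p\ge1}h^{p/2}L_p,
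\]
where the $L_p$ are differential operators with coefficients polynomial in $X$. Let each $Y_j$ be $e^{-|\theta'|z}$ times a polynomial in $z$ with coefficients in $\cS(\R^n)$. The equations
\[
(\partial_z^2-|\theta'|^2)Y_j=-\sum_{p=1}^jL_pY_{j-p}
\]
can be solved successively in this class, with arbitrary boundary values $K_j:=Y_j|_{z=0}$. The corresponding coefficient of $h\partial_nw$ on the boundary is $-|\theta'|K_j+\cdots$.

The Cauchy data of $v^++v^--w$ vanish to all orders in $h$ if
\[
G_j^++G_j^-=K_j,\quad i\tau(G_j^+-G_j^-)=-|\theta'|K_j+\cdots,\quad j\ge0.
\]
Since $i\tau+|\theta'|\ne0$, these equations determine $G_j^+$ and $K_j$ recursively. Borel's lemma then produces $F^+$ and $w$.

Let $\beta$ be a cutoff supported in the chart and equal to $1$ near $\{|x|\le s_0\}$. For $|s|\le s_0$, the function $\beta(v^++v^--w)$ has Cauchy data $O(h^\infty)$. It thus differs from an element of $H_0^2(\Om)$ by $O(h^\infty)$ in $H^2(\Om)$. Also, $f:=(-\Delta+m^2)(\beta w)$ is $O(h^\infty)$ in $L^2(\Om)$, and
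\[
\beta w-(A_D+m^2)^{-1}f\in\cK_m.
\]
Adding the two, we see that $\beta(v^++v^-)$ lies in $\dom(A)$ after a correction. This correction, its Laplacian, and its $s$-derivative are $O(h^\infty)$ in $L^2(\Om)$. The corrected function is the required approximate solution. At $s=-s_0$ the center of $v^+$ lies outside $\overline\Om$, and at $s=s_0$ the center of $v^-$ does. So the pieces fit together. All steps depend smoothly on $(y,\theta)$, which gives the uniformity.
\end{proof}

\begin{lemma}\label{lnoreturn}
Assume Hypothesis \ref{h6}. Let $(x_0,\theta_0)$ be regular and not periodic, and let $0<t_0<T$. Then $(x_0,\theta_0)$ has an open neighborhood $\mathcal U\times\Theta$ such that
\[
\big(\phi_{(k+\rho)\theta},U(s)\phi_{(k+\rho)\theta}\big)\to0\quad\text{as }k\to\infty
\]
for all real $\chi\in C_0^\infty(\mathcal U)$, $\theta\in\Theta$, $\rho\in\R$, and $s\in[t_0,T]$.
\end{lemma}

\begin{proof}
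Apply Lemma \ref{lrefl} with $s_0<d(x_0)/2$. Choose the neighborhood so small that $\mathcal U\subset B(x_0,d(x_0)/4)$ and that its images under $\Phi_s$, $t_0\le s\le T$, stay at a positive distance from it. Take $\psi\in C_0^\infty(\R^n)$ with integral $1$, and write
\[
\phi_{(k+\rho)\theta}(x)=h^{-n/2}\int\psi\big(h^{-1/2}(x-y)\big)\phi_{(k+\rho)\theta}(x)\,dy.
\]
For small $h$ only $y\in\mathcal U$ contribute. The integrand is a packet at $(y,\theta)$, uniformly in $y$, and is supported in $\Om$. Insert this representation into both arguments of the inner product. By Lemma \ref{lrefl}, each of the resulting inner products of packets is $O(h^\infty)$, uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,$(iv)$]
Fix a real $\chi\in C_0^\infty(\Om)$. Put $Q:=\supp(\chi)$ and $t_0:=\frac12\dist(Q,\dOm)$, and let $T>t_0$. Choose a compact set $Z\subset Q\times S^{n-1}$ of regular nonperiodic points whose complement in $Q\times S^{n-1}$ has measure less than $1/T$. Cover $Z$ by finitely many neighborhoods from Lemma \ref{lnoreturn}. Write $\chi^2=\sum_p\psi_p^2$ as a finite sum, with real $\psi_p\in C_0^\infty(\Om)$ whose supports have diameter less than $t_0$ and less than a Lebesgue number of this cover. Then $\cR_\chi=\sum_p\cR_{\psi_p}$.

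Set $T_p(\theta):=T$ if $\supp(\psi_p)\times\{\theta\}$ meets $Z$, and $T_p(\theta):=t_0$ otherwise. Apply Lemma \ref{ltaub} to $\psi_p$ and $T_p$, with $R$ fixed. For $0<s\le t_0$, Lemma \ref{lfree} gives $|D_k|/s=O(1/k)$. For $t_0<s\le T_p(\theta)$, the last term in \eqref{D} vanishes, and $D_k\to0$ boundedly by Lemma \ref{lnoreturn}. Letting $k\to\infty$ and then $R\to\infty$, we obtain
\[
\limsup_{k\to\infty}\frac{|\cR_\chi(k^2)|}{k^{n-1}}\le C_n\sum_p\int_{S^{n-1}}\frac{\|\psi_p\|^2}{T_p(\theta)}\,d\theta\le\frac{C_n}{T}\bigg(\|\chi\|^2+\frac{\|\chi\|_\infty^2}{t_0}\bigg).
\]
Since $T$ is arbitrary, $\cR_\chi(k^2)=o(k^{n-1})$. Proposition \ref{pred} and Lemma \ref{lV} now give \eqref{m5}.
\end{proof}

\section{Examples}\label{s7}

\subsection{The Case of a Ball}
One has $\Gamma(n/2)/(2\sqrt\pi\,\Gamma((n+1)/2))=v_{n-1}/(nv_n)$. For a ball of radius $R$, therefore,
\[
b_n|\dOm|=(2\pi)^{1-n}v_{n-1}\big[(n/4)v_n+v_{n-1}\big]R^{n-1}.
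\]
This agrees with the second coefficient computed from Bessel zeros in \cite[Section 10.2]{AGMT10}.

\subsection{The Case of a Polyhedron}
Let $\Om$ be a bounded Lipschitz polyhedron, and let $(x,\theta)$ have period $s$. Unfolding the trajectory gives a product $x\mapsto Ox+b$ of reflections in faces such that $O\theta=\theta$ and $Ox+b=x+s\theta$. If $O$ is not the identity, then $\theta$ lies in a proper subspace. Otherwise $\theta=b/|b|$. There are countably many such products, so the periodic directions form a null set. Thus \eqref{m5} holds for all such polyhedra, in every dimension and for all $0\le V\in L^\infty(\Om)$.

\subsection{The Case of a Smooth Planar Domain}
According to the preprint \cite{IC26}, the periodic points of the billiard flow have measure zero in every bounded planar domain with $C^\infty$ boundary. Granting this result, which is used nowhere else in the paper, Theorem \ref{main}\,$(iv)$ gives
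\[
N_{K,\Om}(\lambda)=\frac{|\Om|}{4\pi}\lambda-\Big(\frac1{4\pi}+\frac1{\pi^2}\Big)|\dOm|\lambda^{1/2}+o\big(\lambda^{1/2}\big)\quad\text{as }\lambda\to\infty
\]
for every such domain and every $0\le V\in L^\infty(\Om)$.

\end{document}
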